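\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Size}{\mathrm{Size}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Carleson--Hunt Estimates along a Subspace]{Carleson--Hunt Estimates for Multipliers Singular along a Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Muscalu extend the Carleson--Hunt theorem to multilinear symbols singular at one point. We treat symbols singular along a moving translate $\Gamma+N$ of a subspace $\Gamma\subset(\R^d)^n$, and prove that the operator
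\[
\C_m:(f_1,\dots,f_n)\mapsto\sup_{N\in\Gamma^\perp}\Big|\int m(\xi,N)\prod_{j=1}^n\hat f_j(\xi_j)e^{2\pi ix\cdot\xi_j}\,d\xi\Big|
\]
maps $L^{p_1}\times\dots\times L^{p_n}$ into $L^p$ under an explicit dimension condition, with no non-degeneracy assumption. For $d=1$ the condition is also necessary, boundary cases included. In particular, if $d=1$ and $\Gamma$ is in general position, the class satisfies some $L^p$ estimate exactly when $\dim\Gamma<n/2$. As in Kesler's work on semi-degenerate simplex multipliers, summability over the size parameters comes from combining an $\ell^1$ energy with the usual $\ell^2$ energies.
\end{abstract}

\maketitle

\section{Introduction}

The Carleson--Hunt theorem \cite{Car,Hunt} concerns a singular point that moves with $x$, and the Lacey--Thiele theorem \cite{LT97} concerns a singular line that stays fixed. Both have $n$-linear extensions. Let $E=(\R^d)^n$ and let $\Gamma\subsetneq E$ be a subspace. A symbol $m_0$ is \emph{adapted} to $\Gamma$ if $|\partial^\alpha m_0(\xi)|\lesssim_\alpha\operatorname{dist}(\xi,\Gamma)^{-|\alpha|}$ for all $\alpha$. For Schwartz functions $f_1,\dots,f_n$ on $\R^d$ put
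\[
T_{m_0}(\vec f)(x)=\int_E m_0(\xi)\prod_{j=1}^n\hat f_j(\xi_j)e^{2\pi ix\cdot\xi_j}\,d\xi .
\]
Throughout, $1/p=\sum_{j=1}^n1/p_j>0$. In the first direction, Li and Muscalu \cite{LM} prove the following.

\begin{theorem}\label{LMT}
Let $d=1$ and let $m_0$ be adapted to $\{0\}$. Then $\vec f\mapsto\sup_N|T_{m_0(\cdot-N)}(\vec f)|$ maps $L^{p_1}\times\dots\times L^{p_n}$ into $L^p$ whenever $1<p_j\le\infty$.
\end{theorem}

In the second direction, Muscalu, Tao, and Thiele \cite{MTT02} bound $T_{m_0}$ for $d=1$ and non-degenerate $\Gamma$ with $\dim\Gamma<(n+1)/2$. Demeter, Pramanik, and Thiele \cite{DPT} treat generic $\Gamma$ for $d\ge2$, and Vandanjon \cite{Van} treats degenerate $\Gamma$ for $d=1$.

The problem studied here is to combine the two directions, by letting a singular subspace of positive dimension move with $x$. To our knowledge, no estimate for this class of operators was known. In the Bi-Carleson operator \cite{MTT06} the singular line stays fixed and only a cutoff moves. Kesler \cite{Kes2} shows that analogues of that operator for hyperplanes can be unbounded when $n\ge3$. Benea, Bernicot, Lie, and Vitturi \cite{BBLV} bound maximal modulations of the bilinear Hilbert transform, but only for non-resonant phases, which exclude translations of the symbol.

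Write $\xi^\perp$ for the orthogonal projection of $\xi\in E$ onto $\Gamma^\perp$.

\begin{definition}
Let $\M(\Gamma)$ be the class of functions $m(\xi,N)$ on $E\times\Gamma^\perp$ that are smooth where $\xi^\perp\ne N$ and satisfy
\[
|\partial^\alpha m(\xi,N)|\lesssim_\alpha|\xi^\perp-N|^{-|\alpha|}
\]
for all derivatives in $(\xi,N)$. For $m\in\M(\Gamma)$ let $\C_m(\vec f)=\sup_{N\in\Gamma^\perp}|T_{m(\cdot,N)}(\vec f)|$.
\end{definition}

The main example is $m(\xi,N)=m_0(\xi-N)$ with $m_0$ adapted to $\Gamma$. If $m_0$ is invariant under translation along $\Gamma$, as it is for operators given by Calder\'on--Zygmund kernels, then $\C_m$ is the supremum over all translates of $m_0$. Set
\[
\sigma_j=\min\{1/2,\,1-1/p_j\}.
\]
Our first main result is the following.

\begin{theorem}\label{MT}
Let $1<p_j\le\infty$. Suppose that for all subspaces $U_1,\dots,U_n\subset\R^d$, not all zero,
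\begin{equation}\label{cond}
\dim\big(\Gamma\cap(U_1\times\dots\times U_n)\big)<\sum_{j=1}^n\sigma_j\dim U_j .
\end{equation}
Then $\|\C_m(\vec f)\|_p\lesssim\prod_j\|f_j\|_{p_j}$ for every $m\in\M(\Gamma)$.
\end{theorem}

For $\Gamma=\{0\}$ the condition always holds, and we recover Theorem \ref{LMT}. For $A\subset\{1,\dots,n\}$ let $\R^A\subset\R^n$ be the corresponding coordinate subspace. Our second main result shows that on the line nothing more is true.

\begin{theorem}\label{MT2}
Let $d=1$ and $1<p_j<\infty$. Then $\C_m$ maps $L^{p_1}\times\dots\times L^{p_n}$ into $L^p$ for every $m\in\M(\Gamma)$ if and only if
\[
\dim(\Gamma\cap\R^A)<\sum_{j\in A}\sigma_j\qquad\text{for every nonempty }A .
\]
If $\dim(\Gamma\cap\R^A)\ge|A|/2$ for some nonempty $A$, then the unbounded example can be taken of the form $m_0(\xi-N)$.
\end{theorem}

Suppose that $d=1$ and that $\Gamma$ has dimension $k\ge1$ and is a graph over any $k$ of the $n$ coordinates. Then the condition reads $k<\sum_j\sigma_j$. Estimates therefore exist exactly when $k<n/2$, and in that case the target exponents are exactly those with $p>1/(n-k)$. For instance, if $\widehat{\mathcal K}$ is a Mikhlin symbol on $\R^2$, then
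\[
\sup_{a,b\in\R}\Big|\iint f_1(x-s)f_2(x-t)f_3(x+s+t)\,e^{2\pi i(as+bt)}\mathcal K(s,t)\,ds\,dt\Big|
\]
is bounded whenever $\sigma_1+\sigma_2+\sigma_3>1$, which gives every $p>1/2$. When $n=2k$ and $\Gamma$ is non-degenerate, all the operators $T_{m_0}$ are bounded by \cite{MTT02}, but their maximal versions are not.

For general $d$ and $n\ge4$, almost every $\Gamma$ with $\dim\Gamma<nd/2$ satisfies \eqref{cond} for all $p_j\ge2$ (Lemma \ref{generic}). On the other hand, $\dim\Gamma\le d\sum_j\sigma_j$ is necessary whenever $\Gamma$ has codimension at least $d$ and all $p_j$ are finite (Lemma \ref{single}). We do not obtain a full converse for $d\ge2$. Nor do we settle the resonant operator $\sup_N|\mathrm{p.v.}\int f_1(x-t)f_2(x+t)e^{2\pi iNt}\,dt/t|$. It lies exactly on the boundary $n=2k$, and Theorem \ref{MT2} shows that symbol estimates alone cannot bound it.

The proof has a parallel in Kesler's paper \cite{Kes}. In his models one function has no frequency localization, so the $\ell^2$ energies do not suffice to sum over the sizes. He shows that the bilinear part of the model obeys an almost $\ell^1$ energy bound on disjoint tiles, and then takes a geometric mean of the $\ell^1$ and $\ell^2$ bounds. For $\C_m$ the dual function plays the degenerate role. It has an $\ell^1$ energy across the translates of $\Gamma$, namely the mass of Lacey and Thiele \cite{LT00}, and we use no energy from it along $\Gamma$. We show that under \eqref{cond} the product of the $n$ inputs has an energy slightly better than $\ell^1$ along every translate. A geometric mean with the pure $\ell^2$ count then gives summability in all $n+1$ sizes.

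The tree estimate and the tile selection are adapted from \cite{LT00,MTT02,DPT}. Counting trees by products of counting functions is an idea of \cite{DPT}, and the localization follows the sparse domination in \cite{CDO}.

In \S2 we prove a counting inequality for points near $\Gamma$. The counterexamples for Theorem \ref{MT2} occupy \S3, and \S4 proves Theorem \ref{MT}.

\section{Counting Points near a Subspace}

Let $\pi_j\xi=\xi_j$. For sets lying exactly in $\Gamma$, the next lemma is a discrete Brascamp--Lieb inequality, as in \cite{CDKSY}. We need it for sets that are only close to $\Gamma$, with no loss in the number of scales. The choice of norms follows \cite{BCCT}, and the use of entropy follows \cite{CCE}.

\begin{lemma}\label{count}
Let $\theta_1,\dots,\theta_n>0$ satisfy $\dim V<\sum_j\theta_j\dim\pi_jV$ for every nonzero subspace $V\subset\Gamma$. There is $\kappa>0$ such that every finite $S\subset E$ with
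\[
|(\xi-\xi')^\perp|\le\kappa|\xi-\xi'|\qquad\forall\,\xi,\xi'\in S
\]
satisfies $\#S\le\prod_j(\#\pi_jS)^{\theta_j}$.
\end{lemma}

\begin{proof}
We may assume $k=\dim\Gamma\ge1$.

STEP 1: We find $\kappa>0$ and Euclidean norms $\|\cdot\|$ on $E$ and $\|\cdot\|_j$ on $\R^d$ such that
\begin{equation}\label{norms}
\|\pi_j\xi\|_j\le\|\xi\|\ \text{ for all }\xi,\qquad
\|\xi\|^2\le\sum_j\theta_j\|\pi_j\xi\|_j^2\ \text{ if }|\xi^\perp|\le\kappa|\xi| .
\end{equation}
The hypothesis is a finite list of strict inequalities, so it still holds for $\theta_j'=\theta_j/(1+\epsilon)^2$ with $\epsilon>0$ small. Regard $\pi_j$ as a map of $\Gamma$ onto $\pi_j\Gamma$. For symmetric operators $B\ge\mathrm{Id}$ on $\Gamma$ put
\[
F(B)=\sum_j\theta_j'\log\det(\pi_jB\pi_j^*)-\log\det B .
\]

We claim that $F(B)\to\infty$ as $\|B\|\to\infty$. Otherwise there is a sequence with $\|B\|\to\infty$ and $F(B)$ bounded above. Let $\lambda_1\ge\dots\ge\lambda_k\ge\lambda_{k+1}:=1$ be the eigenvalues. We may assume that the orthonormal eigenbases converge to a basis $v_1,\dots,v_k$. Let $V_i=\operatorname{span}(v_1,\dots,v_i)$ and $G_j=\{i:\pi_jV_i\ne\pi_jV_{i-1}\}$. The vectors $\pi_jv_i$, $i\in G_j$, form a basis of $\pi_j\Gamma$. By the Cauchy--Binet formula, eventually $\det(\pi_jB\pi_j^*)\gtrsim\prod_{i\in G_j}\lambda_i$. Summation by parts gives
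\[
F(B)\ge\sum_{i=1}^k\Big(\sum_j\theta_j'\dim\pi_jV_i-i\Big)\log\frac{\lambda_i}{\lambda_{i+1}}-C\ge c\log\lambda_1-C,
\]
which is a contradiction.

Let $B$ minimize $F$. The derivative of $F$ at $B$ in every positive semidefinite direction is nonnegative, so $B^{-1}\le\sum_j\theta_j'\pi_j^*(\pi_jB\pi_j^*)^{-1}\pi_j$. Put $\|v\|^2=B^{-1}v\cdot v$ on $\Gamma$ and $\|u\|_j^2=(\pi_jB\pi_j^*)^{-1}u\cdot u$ on $\pi_j\Gamma$. Then $\|v\|^2\le\sum_j\theta_j'\|\pi_jv\|_j^2$. Also $\|\pi_jv\|_j\le\|v\|$, because $B^{1/2}\pi_j^*(\pi_jB\pi_j^*)^{-1}\pi_jB^{1/2}$ is an orthogonal projection.

Extend $\|\cdot\|_j$ to $\R^d$ in any way, and put $\|\xi\|^2=\|\xi-\xi^\perp\|^2+C|\xi^\perp|^2$. For large $C$ we have $\|\pi_j\xi\|_j^2\le(1+\epsilon)\|\xi\|^2$ on $E$. By compactness, $\|\xi\|^2\le(1+\epsilon)\sum_j\theta_j'\|\pi_j\xi\|_j^2$ on a small cone around $\Gamma$. Dividing each $\|\cdot\|_j^2$ by $1+\epsilon$ gives \eqref{norms}.

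STEP 2: Let $X$ be a random vector taking finitely many values in a Euclidean space, and let $G$ be an independent standard Gaussian. Put
\[
e(X,t)=\mathbb E\big\|X-\mathbb E[X\mid\sqrt t\,X+G]\big\|^2 .
\]
Guo, Shamai, and Verd\'u \cite[Theorem 2]{GSV} prove that the mutual information of $X$ and $\sqrt t\,X+G$ has derivative $e(X,t)/2$ in $t$. This information increases from $0$ to the entropy $H(X)$, so $H(X)=\frac12\int_0^\infty e(X,t)\,dt$.

Use the norms of Step 1. Let $X$ be uniform on $S$, let $Y=\sqrt t\,X+G$, and let $X'$ be a conditionally independent copy of $X$ given $Y$. Since $X-X'$ lies in the cone in \eqref{norms},
\[
e(X,t)=\tfrac12\mathbb E\|X-X'\|^2\le\sum_j\tfrac{\theta_j}2\,\mathbb E\|\pi_jX-\pi_jX'\|_j^2=\sum_j\theta_j\,\mathbb E\big\|\pi_jX-\mathbb E[\pi_jX\mid Y]\big\|_j^2 .
\]
The covariance of $\pi_jG$ is at most the identity. Adding independent Gaussian noise to $\pi_jY$ therefore produces $\sqrt t\,\pi_jX$ plus a standard Gaussian. Hence the last expectation is at most $e(\pi_jX,t)$. Integration in $t$ gives
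\[
\log\#S\le\sum_j\theta_jH(\pi_jX)\le\sum_j\theta_j\log\#\pi_jS.\qedhere
\]
\end{proof}

\begin{lemma}\label{generic}
If $n\ge4$ and $k<nd/2$, then almost every $k$-dimensional $\Gamma$ satisfies \eqref{cond} with all $\sigma_j=1/2$.
\end{lemma}

\begin{proof}
Fix the dimensions $d_j=\dim U_j$, and let $D=\sum d_j>0$ and $r=\lceil D/2\rceil$. For fixed $U_j$, the set of $\Gamma$ with $\dim(\Gamma\cap\prod U_j)\ge r$ is empty or has codimension $r(nd-k-D+r)>D(nd-D)/4$ in the Grassmannian. The tuples $(U_j)$ form a family of dimension $\sum d_j(d-d_j)\le D(nd-D)/n$. The exceptional set thus has positive codimension.
\end{proof}

\section{Counterexamples}

Fix $1<p_j<\infty$. Suppose that $\C_m$ is bounded for every $m$ in a closed subspace of the Fr\'echet space $\M(\Gamma)$. The sets $\{m:\|\C_m\|\le C\}$ are closed by Fatou's lemma, and $\C_{m-m'}\le\C_m+\C_{m'}$. By Baire's theorem the norms are then uniformly bounded on bounded sets of symbols. It therefore suffices to find bounded families of symbols whose operator norms tend to infinity.

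In this section $L_s=4^s$. We write $\varphi$ for a smooth radial bump, on any Euclidean space, with $0\le\varphi\le1$ and $\varphi=1$ on the ball of radius $4$. We write $\beta\ge0$ for a smooth radial function on $\Gamma^\perp$ that is positive exactly when $1<|v|<3$. The use of chirps goes back to \cite{MTT03}, and Case 1 below is close to examples in \cite{Kes2,Van}.

\begin{prop}\label{chirp}
Let $d=1$ and $\dim(\Gamma\cap\R^A)\ge|A|/2$ for some nonempty $A$. Then $\C_m$ is unbounded for some $m\in\M(\Gamma)$ of the form $m_0(\xi-N)$.
\end{prop}

\begin{proof}
Our symbols will be Fourier transforms of finite measures $\mu$, so that
\[
T_{m_0(\cdot-N)}(\vec f)(x)=\int\prod_jf_j(x-y_j)\,e^{2\pi iN\cdot y}\,d\mu(y).
\]
This makes sense for bounded smooth $f_j$. Replacing each $f_j$ by $f_j\varphi(\cdot/R)$ changes the value by $o(1)$ as $R\to\infty$, uniformly in $N$ and $|x|\le R$. We may therefore test on bounded smooth functions, using $L^{p_j}$ averages over long intervals in place of norms. Functions not specified below equal $1$.

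CASE 1: $\Gamma$ contains a coordinate vector, say $e_1$. Choose $l$ with $e_l\notin\Gamma$. Let $\beta_1$ be a bump on $\Gamma^\perp$ with $\beta_1(0)=1$, supported in $|v|<|e_l^\perp|/2$. Put
\[
m_0(\xi)=\sum_{s=1}^Se^{-2\pi i\xi_1/L_s}\beta_1(L_s\xi^\perp-e_l^\perp),\qquad f_1(x)=e^{\pi ix^2},\qquad f_l(x)=\sum_{s=1}^Se^{2\pi ix/L_s}.
\]
The terms of $m_0$ have disjoint supports, so $m_0$ is adapted to $\Gamma$ uniformly in $S$. Since $\xi^\perp$ does not depend on $\xi_1$,
\[
T_{m_0}(\vec f)(x)=\sum_sf_1(x-1/L_s)e^{2\pi ix/L_s}=f_1(x)\sum_se^{\pi i/L_s^2}.
\]
This has modulus at least $S/2$, while the lacunary sum $f_l$ has $L^{p_l}$ average $O(S^{1/2})$.

CASE 2: $\Gamma$ contains no coordinate vector. Let $V=\Gamma\cap\R^A$ and $k=\dim V$, so that $|A|/2\le k\le|A|-1$. As no $e_j$ lies in $V$, there is $c\in\R^A\cap V^\perp$ with $c_j\ne0$ for all $j\in A$. Let $\Pi_V$ and $\Pi$ be the orthogonal projections onto $V$ and $Y=V\oplus\Gamma^\perp$. Since $\Pi$ is injective on $\R^A$, there is a quadratic form $Q$ on $Y$ with $Q(\Pi\eta)=\sum_{j\in A}\eta_j^2/c_j$ for $\eta\in\R^A$. Put
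\[
m_0(\xi)=e^{\pi iQ(\Pi\xi)}\sum_{s=1}^S\varphi(\Pi_V\xi/L_s)\,\beta(L_s\xi^\perp),\qquad f_j(x)=e^{\pi ic_jx^2}\quad(j\in A).
\]
On the support of the $s$th term we have $|\Pi\xi|\lesssim L_s$ and $|\xi^\perp|\simeq1/L_s$. Hence $m_0$ is adapted to $\Gamma$ uniformly in $S$.

The measure $\mu$ is a Schwartz density on $Y$. Take $N=xc^\perp$. Then $xc-N\in\Gamma\cap V^\perp$ is orthogonal to $Y$. Expanding the squares and using Parseval's identity on $\R^A$, we find
\begin{align*}
|T_{m_0(\cdot-N)}(\vec f)(x)|&=\Big|\int e^{\pi i\sum_Ac_jy_j^2}\,d\mu(y)\Big|
\simeq\Big|\int_{\R^A}m_0(\eta)e^{-\pi i\sum_A\eta_j^2/c_j}\,d\eta\Big|\\
&=\sum_s\int_{\R^A}\varphi(\Pi_V\eta/L_s)\beta(L_s\eta^\perp)\,d\eta\simeq\sum_sL_s^{k-(|A|-k)}\ge S .
\end{align*}
All the inputs are unimodular, so the norm is $\gtrsim S$.
\end{proof}

The next example lives at one scale and works in every dimension.

\begin{lemma}\label{single}
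Let $U_j\subset\R^d$ have dimension $d_j$. Put $V=\Gamma\cap\prod U_j$, $k=\dim V$, and $U_0=\{\sum_jv_j:v\in V\}$, and assume $\sum_jd_j-k\ge\dim U_0$. For $L\ge4$ there are symbols $m_L$, bounded in $\M(\Gamma)$ and supported in $1\le L|\xi^\perp-N|\le3$, Schwartz functions $g_{j,L}$ with $\|g_{j,L}\|_{p_j}\lesssim1$, and a linear map $N_L:\R^d\to\Gamma^\perp$, such that
\[
|T_{m_L(\cdot,N_L(x))}(\vec g_L)(x)|\gtrsim L^{k-\sum_j\sigma_jd_j-d/p}\qquad\text{for }|x|\le cL .
\]
In particular, $k\le\sum_j\sigma_jd_j$ if every $\C_m$ is bounded.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the orthogonal projection onto $U_j$, $0\le j\le n$. By hypothesis there is a linear injection $\iota:U_0\to V^\perp\cap\prod U_j$. The map $u\mapsto(\iota u)^\perp$ is injective, so it has a linear left inverse $\jmath:\Gamma^\perp\to U_0$. Let $u_j(\xi_j)=e^{\pi iL|\Pi_j\xi_j|^2}$ if $p_j\ge2$, and $u_j=1$ otherwise. Put
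\begin{align*}
m_L(\xi,N)&=\varphi(\xi)\varphi(N)\beta(L(\xi^\perp-N))\,e^{-2\pi iL\,\jmath(N)\cdot\sum_j\xi_j}\prod_j\overline{u_j(\xi_j)},\\
\hat g_{j,L}(\xi_j)&=L^{d(1-1/p_j)-\sigma_jd_j}\,u_j(\xi_j)\varphi(\Pi_j\xi_j)\varphi(L(\xi_j-\Pi_j\xi_j)).
\end{align*}
Derivatives of $m_L$ of order $\alpha$ are $O(L^{|\alpha|})$, as required. By stationary phase, the inverse Fourier transform of $e^{\pi iL|\cdot|^2}\varphi$ on $U_j$ is $O(L^{-d_j/2}(1+|x|/L)^{-C})$ for every $C$. This gives $\|g_{j,L}\|_{p_j}\lesssim1$.

Let $\nu=\iota(\Pi_0x/L)$ and $N_L(x)=\nu^\perp$. In the integral defining $T_{m_L(\cdot,\nu^\perp)}(\vec g_L)(x)$, the integrand is a nonnegative amplitude times $e^{2\pi i(x-\Pi_0x)\cdot\sum_j\xi_j}$. The amplitude is supported within $O(1/L)$ of both $\prod U_j$ and $\nu+\Gamma$, hence within $O(1/L)$ of $\nu+V$. There the phase is constant up to $O(|x|/L)$.

Finally, the product of the cutoffs is $\gtrsim1$ at every point $\nu+v+w/L$ with $v\in V$, $|v|\le1/2$, $w\in V^\perp$, $|w|\le3$, and $3/2\le|w^\perp|\le2$. These points fill a set of measure $\simeq L^{k-nd}$. Multiplying by the normalizing powers of $L$ gives the claim.
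\end{proof}

\begin{prop}\label{endpoint}
Let $d=1$, and suppose that $k=\dim(\Gamma\cap\R^A)$ satisfies $\sum_{j\in A}\sigma_j\le k<|A|/2$. Then $\C_m$ is unbounded for some $m\in\M(\Gamma)$.
\end{prop}

\begin{proof}
The set $A_0=\{j\in A:p_j<2\}$ is nonempty. Apply Lemma \ref{single} with $\prod U_j=\R^A$, which is allowed since $|A|-k\ge1$. For $j\in A_0$ the function $g_j=g_{j,L}=\check\varphi$ does not depend on $L$. For $j\notin A_0$ we have $|g_{j,L}(x)|\lesssim L^{-1/p_j}(1+|x|/L)^{-2}$. With independent random signs, put
\[
m=\sum_{s=1}^S\varepsilon_sm_{L_s},\qquad g_j=\sum_{s=1}^S\varepsilon_{j,s}\,g_{j,L_s}\quad(j\notin A_0).
\]
Then $m$ is bounded in $\M(\Gamma)$, and $\|g_j\|_{p_j}\lesssim S^{1/p_j}$ for $j\notin A_0$.

Let $cL_s/2<|x|\le cL_s$. Then $T_{m(\cdot,N_{L_s}(x))}(\vec g)(x)$ is a multilinear form in the signs. Its coefficient of $\varepsilon_s\prod_j\varepsilon_{j,s}$ has modulus $\gtrsim L_s^{-1/p}$. The multiple Khintchine inequality gives $\mathbb E\,\C_m(\vec g)(x)^p\gtrsim L_s^{-1}$. Hence $\|\C_m(\vec g)\|_p\gtrsim S^{1/p}$ for some choice of signs, and the operator norm is $\gtrsim S^{\sum_{j\in A_0}1/p_j}$.
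\end{proof}

Propositions \ref{chirp} and \ref{endpoint}, together with Theorem \ref{MT}, prove Theorem \ref{MT2}.

\section{$\C_m$ Estimates}

This section proves Theorem \ref{MT}. We begin by fixing exponents. Let $q_j=2$ if $p_j>2$, and otherwise take $q_j\in(1,p_j)$ close to $p_j$. Since \eqref{cond} is a finite list of strict inequalities, we can choose these $q_j$, and numbers $r_j>q_j'$ and $0<\theta_j<1/r_j$, so that \eqref{cond} holds with $\theta_j$ in place of $\sigma_j$. Taking $U_j=\pi_jV$ shows that Lemma \ref{count} applies. Next choose $\tau\in(0,1)$, then $r_0=q_0\in(1,2)$, and then $\epsilon>0$, so that
\begin{equation}\label{exps}
(1-\tau)r_0\le1-\epsilon,\qquad\big((1-\tau)\theta_j+\tau\big)r_j\le1-\epsilon\quad(1\le j\le n).
\end{equation}
If $p>1$ we also require $q_0<p'$.

\subsection{Time-Frequency Definitions}

A dyadic cube $I\subset\R^d$ has side $\ell(I)$ and center $c_I$. Put
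\[
w_I(x)=\Big(1+\frac{|x-c_I|^2}{\ell(I)^2}\Big)^{-2dn},\qquad\av f_{q,I}=\Big(\frac1{|I|}\int|f|^qw_I\Big)^{1/q}.
\]
Note that $1/w_I$ is a polynomial, and that $w_I\lesssim w_J$ when $I\subset J$. Let $M$ be the Hardy--Littlewood maximal operator and $M_qf=(M|f|^q)^{1/q}$. Fix
\[
b=2n\sqrt d+1,\qquad K=4n^2db .
\]

\begin{definition}
A \emph{tile} is a pair $P=(I_P,\xi_P)$, where $I_P$ is a dyadic cube, $\rho_P=1/\ell(I_P)$, and $\xi_P\in\rho_P\Z^d$. A \emph{wave packet} on $P$ is a function $\phi$ with Fourier support in $B(\xi_P,b\rho_P)$ and $|\phi|\le|I_P|^{-1}w_{I_P}^2$. Let $a(f,P)$ be the supremum of $|\langle f,\phi\rangle|$ over these wave packets.
\end{definition}

\begin{definition}
A \emph{multi-tile} is a pair $P=(I_P,\xi_P)$ with $\xi_P\in\rho_P\Z^{dn}\subset E$. Its components are the tiles $P_j=(I_P,\pi_j\xi_P)$, $1\le j\le n$, and the pair $P_0=(I_P,\xi_P^\perp)$.
\end{definition}

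\begin{definition}
Let $N:\R^d\to\Gamma^\perp$ be measurable. A \emph{$\Lambda$-model} for $f_0,\dots,f_n$ is a sum
\[
\Lambda_\PP=\sum_{P\in\PP}\Big|\int f_0(x)\,c_P(N(x))\,\Psi_P(x)\,dx\Big|
\]
over a finite set $\PP$ of multi-tiles, where:
\begin{enumerate}
\item $c_P$ is a function on $\Gamma^\perp$ with $|c_P|+\rho_P|\nabla c_P|\le1$, and $c_P(\zeta)=0$ unless $K\rho_P\le|\xi_P^\perp-\zeta|\le9K\rho_P$;
\item $\Psi_P$ has Fourier support in $B(\sum_j\pi_j\xi_P,b\rho_P)$, and $|\Psi_P|\le A_Pw_{I_P}^3$, where $A_P=\prod_{j=1}^na(f_j,P_j)$.
\end{enumerate}
\end{definition}

We use the John--Nirenberg inequality in the following form; see \cite[Chapter 2]{MS}. For a finitely supported family $\alpha_I\ge0$, the quantities
\begin{equation}\label{JN}
\sup_{J\text{ dyadic}}|J|^{-1/s}\Big\|\sum_{I\subset J}\alpha_I1_I\Big\|_s,\qquad0<s<\infty,
\end{equation}
are comparable to one another, with constants depending only on the exponents and $d$.

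\subsection{Reduction to the $\Lambda$-Model}

Theorem \ref{MT} will follow from a local estimate.

\begin{theorem}\label{DT}
Let $\I$ be a collection of dyadic subcubes of a dyadic cube $J_0$, such that $I\in\I$ and $I\subset J\subset J_0$ imply $J\in\I$ for dyadic $J$. Suppose that $\av{f_j}_{q_j,I}\le1$ for all $I\in\I$ and $0\le j\le n$. Then $\Lambda_\PP\lesssim|J_0|$ for every $\Lambda$-model whose cubes $I_P$ belong to $\I$.
\end{theorem}

\begin{prop}
Theorem \ref{DT} implies Theorem \ref{MT}.
\end{prop}

\begin{proof}
We may assume that no $f_j$ is zero. The function $N\mapsto T_{m(\cdot,N)}(\vec f)(x)$ is continuous. It therefore suffices to estimate
\begin{equation}\label{lin}
\int f_0(x)\,T_{m(\cdot,N(x))}(\vec f)(x)\,dx
\end{equation}
for measurable $N$ and bounded, compactly supported $f_0$.

\emph{Discretization.} Take smooth $\psi$ supported in $[2,8]$ with $\sum_{\rho\in2^\Z}\psi(t/K\rho)=1$ for $t>0$. Take smooth $\vartheta$ supported in $[-1,1]^{dn}$ whose integer translates sum to $1$. Then $m$ is the sum, over $\rho\in2^\Z$ and $\xi\in\rho\Z^{dn}$, of
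\[
m_{\rho,\xi}(\eta,N)=m(\eta,N)\,\psi\Big(\frac{|\eta^\perp-N|}{K\rho}\Big)\vartheta\Big(\frac{\eta-\xi}\rho\Big).
\]
This piece vanishes unless $K\rho\le|\xi^\perp-N|\le9K\rho$. Let $\tilde\vartheta\in C_c^\infty((-2,2)^d)$ equal $1$ on $[-1,1]^d$. A Fourier series in $\eta$ gives
\[
m_{\rho,\xi}(\eta,N)=\sum_{\nu\in\Z^{dn}}c_{\rho,\xi,\nu}(N)\prod_j\hat\phi_j(\eta_j),\qquad\hat\phi_j(\eta_j)=\tilde\vartheta\Big(\frac{\eta_j-\xi_j}\rho\Big)e^{2\pi i\nu_j\cdot(\eta_j-\xi_j)/4\rho},
\]
where $|c_{\rho,\xi,\nu}|+\rho|\nabla c_{\rho,\xi,\nu}|$ decays faster than any power of $|\nu|$.

For $\ell(I)=1/\rho$, let $\omega_I$ be the convolution of $1_I$ with $\rho^d\omega(\rho\,\cdot)$. Here $\omega$ is a Schwartz function of integral $1$ with Fourier support in the unit ball, so the $\omega_I$ sum to $1$. For $P=(I,\xi)$ put $\Psi_P=\omega_I\prod_j(f_j*\phi_j)$. The function $\overline{\phi_j(x-\cdot)}$ is $O((1+|\nu|)^Cw_I(x)^{-2})$ times a wave packet on $P_j$. Hence $|\Psi_P|\lesssim(1+|\nu|)^CA_Pw_I^3$, and $\Psi_P$ has the required Fourier support.

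For fixed $(\rho,\xi)$ the sums in $\nu$ and $I$ converge absolutely and boundedly, and so does the sum of the resulting operators over $(\rho,\xi)$. Thus \eqref{lin} is bounded by a constant times the supremum of $\Lambda_\PP$ over all $\Lambda$-models.

\emph{Stopping cubes.} For dyadic $I\subset J$ we have $|I|^{-1}w_I\lesssim|J|^{-1}w_J$ outside $3J$, so
\[
\av f_{q,I}\lesssim\av f_{q,J}+\inf_IM_q(f1_{3J}).
\]
Consider the maximal $I\subset J$ with $\av{f_j}_{q_j,I}>C\av{f_j}_{q_j,J}$ for some $0\le j\le n$. For large $C$ they cover at most half of $J$, by the weak type inequality for $M$. Start from finitely many disjoint cubes containing all the $I_P$, and iterate. We obtain a family $\mathcal S$ of cubes with pairwise disjoint subsets $E_J\subset J$ such that $|E_J|\ge|J|/2$. Apply Theorem \ref{DT}, after normalizing, to the cubes whose smallest ancestor in $\mathcal S$ is $J$. This gives
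\[
\Lambda_\PP\lesssim\sum_{J\in\mathcal S}|J|\av{f_0}_{q_0,J}\,G_J,\qquad G_J=\prod_{j=1}^n\av{f_j}_{q_j,J}.
\]

\emph{Conclusion.} Let $G=\prod_{j=1}^nM_{q_j}f_j$, so that $\|G\|_p\lesssim\prod\|f_j\|_{p_j}$. For all $y$,
\begin{equation}\label{GJ}
G_J\lesssim(1+|y-c_J|/\ell(J))^{dn}G(y).
\end{equation}
If $p>1$, then $\Lambda_\PP\lesssim\int G\,M_{q_0}f_0\lesssim\|G\|_p\|f_0\|_{p'}$, and we are done by duality.

If $p\le1$, take $|f_0|\le G^{p-1}$. Then \eqref{GJ} gives $\av{f_0}_{q_0,J}\lesssim G_J^{p-1}$, so $\Lambda_\PP\lesssim\sum|J|G_J^p\lesssim\int G^p$. It follows that $\int\C_m(\vec f)G^{p-1}\lesssim\int G^p$. By H\"older's inequality,
\[
\int\C_m(\vec f)^p\le\Big(\int\C_m(\vec f)G^{p-1}\Big)^p\Big(\int G^p\Big)^{1-p}\lesssim\int G^p.\qedhere
\]
\end{proof}

\subsection{Estimates for the $\Lambda$-Model}

We now work under the hypotheses of Theorem \ref{DT}. Let $W\ge9K$ be a width. Implicit constants may depend on $W$, which in the end takes only two values.

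\begin{definition}
A \emph{top} is a pair $(J,\eta)$ with $J\in\I$ and $\eta$ in $\R^d$, $\Gamma^\perp$, or $E$. It \emph{$W$-covers} a pair $(I,\xi)$ of the same kind if $I\subset J$ and $|\xi-\eta|\le W/\ell(I)$. A tile $P$ is \emph{lacunary} for $\eta\in\R^d$ if $(\xi_P-\eta)\cdot e\ge4b\rho_P$ for some $e\in\{\pm e_1,\dots,\pm e_d\}$.
\end{definition}

\begin{definition}
For $1\le j\le n$ let
\[
\Size_j^W(\PP)=\sup_{(J,\eta)}\Big(\frac1{|J|}\sum_{P}|I_P|\,a(f_j,P)^2\Big)^{1/2},
\]
where $P$ runs over the distinct $j$th components of members of $\PP$ that are $W$-covered by $(J,\eta)$ and lacunary for $\eta$. Let
\[
\Size_0^W(\PP)=\sup_{(J,\zeta)}\Big(\frac1{|J|}\int_{|N(x)-\zeta|\le4W/\ell(J)}|f_0|^{q_0}w_J^2\,dx\Big)^{1/q_0},
\]
where $(J,\zeta)$ runs over the tops that $W$-cover $P_0$ for some $P\in\PP$.
\end{definition}

The sizes increase with $\PP$ and with $W$. A single tile is lacunary for a suitable top over its own cube, so $a(f_j,P_j)\le\Size_j^W(\PP)$ for $P\in\PP$.

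\subsubsection{Tree Estimates}

\begin{lemma}\label{tree}
If a top $(J,\eta)$ with $\eta\in E$ $W$-covers every member of $\PP$, then
\[
\Lambda_\PP\lesssim|J|\prod_{j=0}^n\Size_j^W(\PP).
\]
\end{lemma}

\begin{proof}
Put $\delta=\Size_0^W(\PP)$, $S=\prod_{j\ge1}\Size_j^W(\PP)$, and $\zeta=\eta^\perp$. Then $A_P\le S$, and each cube carries $O(1)$ members of $\PP$. After multiplying the $\Psi_P$ by unimodular constants, we have $\Lambda_\PP=\int f_0\sum_Pc_P(N)\Psi_P$.

Partition $\R^d$ into the maximal dyadic cubes $R$ such that $3R$ contains no $I_P$. The triple of the parent of $R$ contains some $I_P$, so $\operatorname{dist}(R,J)\lesssim\ell(R)$. Hence the cubes with $\ell(R)\le\ell(J)$ lie in a fixed dilate of $J$, and there are $O(1)$ cubes $R$ of each larger side. On each $R$ we split the sum in two.

CASE 1: $\ell(I_P)\le\ell(R)$. Then $I_P\cap3R=\emptyset$. H\"older's inequality and the top $(I_P,\xi_P^\perp)$ give
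\[
\int_R|f_0\,c_P(N)\Psi_P|\lesssim\delta S\,|I_P|\sup_Rw_{I_P}.
\]
The sum of $|I_P|\sup_Rw_{I_P}$ over these $P$ is $O(|R|)$. When $\ell(R)>\ell(J)$ it is also $O(|J|\,\ell(J)/\ell(R))$. The total contribution is $O(\delta S|J|)$.

CASE 2: $\ell(I_P)>\ell(R)$. If $c_P(N(x))\ne0$, then $|N(x)-\zeta|\le2W\rho_P\le W/\ell(R)$. This part of the sum is therefore supported in
\[
\Omega=\bigcup_{\ell(R)<\ell(J)}\{x\in R:|N(x)-\zeta|\le W/\ell(R)\}.
\]
For each such $R$, the triple of its parent contains some $I_{P'}$, and $\ell(I_{P'})\le4\ell(R)$. Let $J_R\supset I_{P'}$ be the dyadic cube of side $\max\{2\ell(R),\ell(I_{P'})\}$. Then $J_R\subset J$, the top $(J_R,\zeta)$ $W$-covers $P_0'$, and $w_{J_R}\gtrsim1$ on $R$. Hence $\int_{\Omega\cap R}|f_0|^{q_0}\lesssim\delta^{q_0}|R|$, and so
\begin{equation}\label{Omega}
\int_\Omega|f_0|^{q_0}\lesssim\delta^{q_0}|J|,\qquad|\Omega|\lesssim|J| .
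\end{equation}

Next, we have
\[
c_P(N(x))=\big[c_P(\zeta)+O(|N(x)-\zeta|/\rho_P)\big]1_{|N(x)-\zeta|\le2W\rho_P},
\]
and $\sum_{\rho_P=\rho}|\Psi_P|\lesssim S$ for each $\rho$. The errors form a geometric series. The present part of the sum is thus $O(S+F(x))$, where
\[
F=\sup_{\alpha\le\alpha'}\Big|\sum_{\alpha\le\rho_P\le\alpha'}c_P(\zeta)\Psi_P\Big| .
\]
By \eqref{Omega} and H\"older's inequality, it remains to prove $\|F\|_s\lesssim S|J|^{1/s}$ for $s=q_0'>2$.

If $c_P(\zeta)\ne0$, then $|\xi_P-\eta|\ge K\rho_P$. So some $j$ has $|\pi_j(\xi_P-\eta)|\ge K\rho_P/\sqrt n$, and $P_j$ is lacunary for $\eta_j$. By the choice of $K$, either a second component $P_i$ is lacunary for $\eta_i$, or
\begin{equation}\label{outlac}
4b\rho_P\le\Big|\sum_i\pi_i(\xi_P-\eta)\Big|\le nW\rho_P .
\end{equation}
Split the multi-tiles into $O(1)$ families according to the indices and the alternative.

For a family of the first kind, Cauchy--Schwarz gives $\sum_{I_P\subset J'}|I_P|A_P\lesssim S|J'|$ for all dyadic $J'$. Since $w_I\lesssim(M1_I)^2$, the Fefferman--Stein inequality and \eqref{JN} give $\|\sum A_Pw_{I_P}\|_s\lesssim S|J|^{1/s}$, which suffices.

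For a family of the second kind, $\sum_{I_P\subset J'}|I_P|A_P^2\lesssim S^2|J'|$. By \eqref{outlac}, the function $F_\rho=\sum_{\rho_P=\rho}c_P(\zeta)\Psi_P$ has Fourier support at distance $\simeq\rho$ from $\sum_i\eta_i$. Split the scales into $O(1)$ widely spaced classes. Within a class, every partial sum is dominated by $M(\sum_\rho F_\rho)$. The Littlewood--Paley inequality, followed by Fefferman--Stein and \eqref{JN}, bounds the contribution to $\|F\|_s$ by
\[
\Big\|\Big(\sum_\rho|F_\rho|^2\Big)^{1/2}\Big\|_s\lesssim\Big\|\sum_PA_P^2w_{I_P}\Big\|_{s/2}^{1/2}\lesssim S|J|^{1/s}.\qedhere
\]
\end{proof}

\subsubsection{Size Restrictions}

\begin{lemma}\label{size}
Let $1<s\le2$. Let $T$ be a finite set of tiles with cubes in $\I$, all $W$-covered by $(J,\eta)$ and lacunary for $\eta$. Then
\[
\Big(\frac1{|J|}\sum_{P\in T}|I_P|\,a(g,P)^2\Big)^{1/2}\lesssim\sup_{I\in\I}\av g_{s,I}.
\]
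Consequently $\Size_j^W(\PP)\lesssim1$ for all $0\le j\le n$.
\end{lemma}

\begin{proof}
Let $\phi$ be a wave packet on $P\in T$, and put $\rho=\rho_P$. Since $1/w_J$ is a polynomial, $\phi/w_J$ has Fourier support in the annulus $3b\rho\le|\cdot-\eta|\le2W\rho$. Also $|\phi/w_J|\lesssim|I_P|^{-1}w_{I_P}$. Let $\Delta_\rho$ be a smooth Littlewood--Paley projection, centered at $\eta$, whose symbol is $1$ on this annulus. Then $a(g,P)\lesssim\inf_{I_P}M(\Delta_\rho(gw_J))$. The Fefferman--Stein and Littlewood--Paley inequalities give
\[
\Big\|\Big(\sum_{P\in T}a(g,P)^21_{I_P}\Big)^{1/2}\Big\|_s\lesssim\|gw_J\|_s\le|J|^{1/s}\av g_{s,J}.
\]
The same holds for the tiles below any $J'\in\I$ with $J'\subset J$. The inequality now follows from \eqref{JN}. It bounds the sizes with $j\ge1$, and $\Size_0^W\le1$ because $w_J^2\le w_J$.
\end{proof}

\subsubsection{$\ell^2$-Energy Estimates}

Say that a finite set $\T$ of tops has \emph{packing constant} $A$ if
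\[
\sum_{(J,\eta)\in\T:\,J\subset J'}|J|\le A|J'|\qquad\text{for all dyadic }J'.
\]
It is enough to check this for $J'\in\I$.

\begin{lemma}\label{l2}
Let $1\le j\le n$ and $\Size_j^W(\PP)\le\lambda\lesssim1$. There is a set $\T$ of tops with packing constant $O(\lambda^{-r_j})$ such that the multi-tiles $P\in\PP$ for which $P_j$ is not $W$-covered by a member of $\T$ have $\Size_j^W\le\lambda/2$.
\end{lemma}

\begin{proof}
Write $f=f_j$ and $q=q_j$, and work with the set of $j$th components. Treat each $e\in\{\pm e_1,\dots,\pm e_d\}$ in turn. For a top $(J,\eta)$, let $T$ be the set of remaining tiles that it $W$-covers and that satisfy $(\xi_P-\eta)\cdot e\ge4b\rho_P$. Call the top eligible if
\[
\sum_{P\in T}|I_P|\,a(f,P)^2\ge\lambda^2|J|/(8d).
\]
Select an eligible top with $\eta\cdot e$ maximal; one exists by compactness. Remove all the tiles it $W$-covers, and repeat until no top is eligible. After all $2d$ directions have been treated, the remaining size is at most $\lambda/2$.

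Fix $e$, and denote the selected tops by $(J_T,\eta_T)$. The sets $T$ are pairwise disjoint. We claim that for $P\in T$ and $P'\in T'$,
\begin{equation}\label{disj}
\rho_{P'}\ge W\rho_P\ \text{ and }\ |\xi_P-\xi_{P'}|\le\tfrac52b\rho_{P'}\quad\Longrightarrow\quad I_{P'}\cap J_T=\emptyset .
\end{equation}
Indeed, the hypotheses give $|\eta_T-\xi_{P'}|<4b\rho_{P'}$, so $\eta_T\cdot e>\eta_{T'}\cdot e$. Hence $T$ was selected before $T'$. If $I_{P'}$ met $J_T$, it would lie in $J_T$, and $P'$ would have been removed at that step.

Fix $J'\in\I$, keep only the $T$ with $J_T\subset J'$, and let $X=\sum_T|J_T|$. Since $r_j>q'$, there is $s\in(1,q)$ with $2+s(2-q)/(q-s)\le r_j$. Put $H=(c\lambda)^{-s/(q-s)}$ and $g=f1_{|f|\le H}$. For $I\in\I$,
\[
\av{f-g}_{s,I}\le H^{1-q/s}=c\lambda,\qquad\av g_{2,I}^2\le H^{2-q}.
\]
Choose wave packets $\phi_P$ with $|\langle f,\phi_P\rangle|\ge a(f,P)/2$, and put $\gamma_P=\langle g,\phi_P\rangle$. If $c$ is small, Lemma \ref{size} applied to $f-g$ shows that $|\gamma_P|\lesssim\lambda$ and $\sum_{P\in T}|I_P||\gamma_P|^2\simeq\lambda^2|J_T|$. With $\tilde\phi_P=\phi_P/w_{J'}$, we obtain
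\begin{equation}\label{bessel}
\lambda^2X\simeq\sum_P|I_P||\gamma_P|^2\le\|gw_{J'}\|_2\Big\|\sum_P|I_P|\gamma_P\tilde\phi_P\Big\|_2 .
\end{equation}

Expand the square of the last norm. For $\rho_{P'}\ge\rho_P$, the inner product $\langle\tilde\phi_P,\tilde\phi_{P'}\rangle$ vanishes unless $|\xi_P-\xi_{P'}|\le b(\rho_P+\rho_{P'})$, and
\[
|I_P||I_{P'}|\,|\langle\tilde\phi_P,\tilde\phi_{P'}\rangle|\lesssim\int_{I_{P'}}w_{I_P}.
\]
By Schur's test, the pairs with $\rho_P\le\rho_{P'}<W\rho_P$ contribute $O(\lambda^2X)$.

Now fix $P\in T$, and consider the $P'$ with $\rho_{P'}\ge W\rho_P$ and nonzero inner product. By \eqref{disj} their cubes lie outside $J_T$. If two of them have scales differing by a factor of at least $W$, then \eqref{disj} applies to that pair too, and their cubes are disjoint. So these cubes have bounded overlap. The remaining pairs therefore contribute at most a constant times
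\[
\lambda^2\sum_T\sum_{P\in T}\int_{\R^d\setminus J_T}w_{I_P}\lesssim\lambda^2\sum_T\sum_{\ell\le\ell(J_T)}\frac{\ell}{\ell(J_T)}|J_T|\lesssim\lambda^2X,
\]
where $\ell$ is dyadic. Inserting this in \eqref{bessel} gives $X\lesssim\lambda^{-2}H^{2-q}|J'|\lesssim\lambda^{-r_j}|J'|$.
\end{proof}

\subsubsection{$\ell^1$-Energy Estimates}

We first treat the dual function. Recall that $r_0=q_0$ is close to $1$.

\begin{lemma}\label{l1}
Let $\Size_0^W(\PP)\le\lambda$. There is a set $\T$ of tops with packing constant $O(\lambda^{-r_0})$ such that the multi-tiles $P\in\PP$ for which $P_0$ is not $9W$-covered by a member of $\T$ have $\Size_0^W\le\lambda/2$.
\end{lemma}

\begin{proof}
For each $P$ with $\Size_0^W(\{P\})>\lambda/2$, choose a top $(J,\zeta)$ that witnesses this. Since $w_J^2\lesssim\sum_{k\ge0}2^{-8dnk}1_{2^kJ}$, there is $k\ge0$ with
\begin{equation}\label{heavy}
\int_{\{x\in2^kJ:\,|N(x)-\zeta|\le4W/\ell(J)\}}|f_0|^{q_0}\gtrsim2^{(8dn-1)k}\lambda^{q_0}|J| .
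\end{equation}
For each $k$, go through the corresponding witnesses in order of decreasing $\ell(J)$. Select a witness if its box $2^kJ\times B(\zeta,4W/\ell(J))$ misses the boxes already selected. The domains of integration in \eqref{heavy} are then disjoint for the selected witnesses.

The box of any witness $(J_1,\zeta_1)$ meets the box of a selected $(J,\zeta)$ with $\ell(J)\ge\ell(J_1)$. Let $\tilde J\supset J_1$ be the dyadic cube of side $\ell(J)$. Then $\tilde J\in\I$, $\tilde J\subset C2^kJ$, and $|\zeta-\zeta_1|\le8W/\ell(J_1)$. So $(\tilde J,\zeta)$ $9W$-covers every $P_0$ that $(J_1,\zeta_1)$ $W$-covers.

Let $\T$ consist of these tops $(\tilde J,\zeta)$. Each selected witness produces $O(2^{kd})$ of them. For $J'\in\I$, disjointness and \eqref{heavy} give
\[
\sum_{\tilde J\subset J'}|\tilde J|\lesssim\sum_k2^{kd}\,2^{-(8dn-1)k}\lambda^{-q_0}\int_{C2^kJ'}|f_0|^{q_0}\lesssim\lambda^{-q_0}|J'|\sum_k2^{k(d+1-4dn)}.
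\]
The last series converges.
\end{proof}

Suppose that $\Size_j^W(\PP)\le\lambda_j\lesssim1$ for $0\le j\le n$, with each $\lambda_j$ a power of $2$. Iterate Lemmas \ref{l2} and \ref{l1} separately for each $j$, and intersect the resulting partitions. A multi-tile that is never removed has some size equal to zero, so by Lemma \ref{tree} it contributes nothing. After discarding such multi-tiles we obtain
\begin{equation}\label{decomp}
\PP=\bigcup_{\vec\mu}\PP(\vec\mu),\qquad\mu_j\in2^\Z,\quad\mu_j\le\lambda_j,\qquad\Size_j^W(\PP(\vec\mu))\le\mu_j .
\end{equation}
For each $\vec\mu$ and $j$, the $j$th components of the members of $\PP(\vec\mu)$ are covered by a set $\T_j$ of tops with packing constant $O(\mu_j^{-r_j})$. The width of the covering is $W$ for $j\ge1$ and $9W$ for $j=0$.

Call a set of multi-tiles \emph{$D$-separated} if $|\xi_P-\xi_{P'}|>D\max\{\rho_P,\rho_{P'}\}$ whenever $P\ne P'$ and $I_P\cap I_{P'}\ne\emptyset$. With $\kappa$ from Lemma \ref{count}, fix $L$ such that
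\[
18+2\sqrt n\le\kappa(L-2\sqrt n).
\]
Note that $L$ does not depend on $W$. The following bound is our analogue of Kesler's $\ell^1$ energy estimate.

\begin{theorem}\label{l1T}
If $\QQ\subset\PP(\vec\mu)$ is $LW$-separated, then
\[
\sum_{Q\in\QQ}|I_Q|\lesssim|J_0|\prod_{j=0}^n\mu_j^{-(1-\epsilon)} .
\]
\end{theorem}

\begin{proof}
Let $\mathcal N_j=\sum_{(J,\eta)\in\T_j}1_J$. By \eqref{JN}, $\|\mathcal N_j\|_s\lesssim\mu_j^{-r_j}|J_0|^{1/s}$ for every $s<\infty$.

Fix $x$, and let $\QQ_x=\{Q\in\QQ:x\in I_Q\}$. For $Q\in\QQ_x$, choose tops in $\T_0,\dots,\T_n$ covering its components. Their frequencies give points $\zeta(Q)\in\Gamma^\perp$ and $\eta(Q)\in E$ with
\[
|\zeta(Q)-\xi_Q^\perp|\le9W\rho_Q,\qquad|\eta(Q)-\xi_Q|\le\sqrt n\,W\rho_Q .
\]
Here $\zeta(Q)$ takes at most $\mathcal N_0(x)$ values, and $\pi_j\eta(Q)$ takes at most $\mathcal N_j(x)$ values.

Let $Q\ne Q'$ belong to $\QQ_x$, and put $\rho=\max\{\rho_Q,\rho_{Q'}\}$. Then $|\eta(Q)-\eta(Q')|\ge(L-2\sqrt n)W\rho$. In particular $\eta$ is injective on $\QQ_x$, which gives the $\ell^2$ bound
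\[
\#\QQ_x\le\prod_{j=1}^n\mathcal N_j(x).
\]
If in addition $\zeta(Q)=\zeta(Q')$, then
\[
|(\eta(Q)-\eta(Q'))^\perp|\le(18+2\sqrt n)W\rho\le\kappa|\eta(Q)-\eta(Q')| .
\]
Applying Lemma \ref{count} for each value of $\zeta$ gives the $\ell^1$ bound
\[
\#\QQ_x\le\mathcal N_0(x)\prod_{j=1}^n\mathcal N_j(x)^{\theta_j}.
\]
Take the geometric mean of the two bounds with weights $\tau$ and $1-\tau$, and integrate over $J_0$. H\"older's inequality and \eqref{exps} finish the proof, since $\mu_j\lesssim1$.
\end{proof}

\subsubsection{Synthesis}

Theorem \ref{l1T} needs a separation larger than the width that the tree estimate allows. We bridge this gap by using two widths,
\[
W_0=9K,\qquad W_1=2LW_0 .
\]

\begin{lemma}\label{sep}
If $\PP$ is $LW_0$-separated and $\Size_j^{W_0}(\PP)\le\lambda_j\lesssim1$ for $0\le j\le n$, then $\Lambda_\PP\lesssim|J_0|\prod_{j=0}^n\lambda_j^\epsilon$.
\end{lemma}

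\begin{proof}
Use \eqref{decomp} with width $W_0$. By Lemma \ref{tree}, a single $P\in\PP(\vec\mu)$ contributes $O(|I_P|\prod_j\mu_j)$. Theorem \ref{l1T} then gives $\Lambda_{\PP(\vec\mu)}\lesssim|J_0|\prod_j\mu_j^\epsilon$. Now sum over $\mu_j\le\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DT}]
By Lemma \ref{size}, we may decompose $\PP$ as in \eqref{decomp} with width $W_1$ into classes $\PP(\vec\lambda)$ with $\lambda_j\lesssim1$. It suffices to prove
\begin{equation}\label{goal}
\Lambda_{\PP(\vec\lambda)}\lesssim|J_0|\prod_{j=0}^n\lambda_j^\epsilon,
\end{equation}
because the right side is summable over dyadic $\lambda_j\lesssim1$.

Go through $\PP(\vec\lambda)$ in order of decreasing $\ell(I_P)$. Select a multi-tile unless it is $LW_1$-covered by one already selected, regarded as a top. The selected set $\QQ$ is $LW_1$-separated, and every member of the class is $LW_1$-covered by a member of $\QQ$.

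First consider the multi-tiles that are $W_1$-covered by some member of $\QQ$. By Lemma \ref{tree} and Theorem \ref{l1T}, they contribute at most a constant times
\[
\sum_{Q\in\QQ}|I_Q|\prod_{j=0}^n\lambda_j\lesssim|J_0|\prod_{j=0}^n\lambda_j^\epsilon .
\]

Let $\PP'$ consist of the other members of the class. Suppose that $P,P'\in\PP'$ satisfy $I_{P'}\subset I_P$ and $\rho_{P'}\ge2L\rho_P$. We claim that $|\xi_P-\xi_{P'}|>LW_0\rho_{P'}$. If not, choose $Q\in\QQ$ that $LW_1$-covers $P$. Then $I_{P'}\subset I_Q$ and
\[
|\xi_{P'}-\xi_Q|\le LW_0\rho_{P'}+LW_1\rho_P\le W_1\rho_{P'},
\]
contrary to $P'\in\PP'$.

Split $\PP'$ into $O(1)$ families in which distinct scales differ by a factor of at least $2L$, and distinct frequencies at a common scale $\rho$ are more than $LW_0\rho$ apart. By the claim, each family is $LW_0$-separated. Its sizes at width $W_0$ are at most its sizes at width $W_1$, hence at most $\lambda_j$. Lemma \ref{sep} now gives \eqref{goal}. This proves Theorem \ref{DT}, and with it Theorem \ref{MT}.
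\end{proof}

\end{document}
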